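\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Nbb}{\mathbb{N}}
\newcommand{\aca}{\mathsf{ACA}_0}
\newcommand{\atr}{\mathsf{ATR}_0}
\newcommand{\kp}{\mathsf{KP}}
\newcommand{\Det}{\Sigma^0_2\mbox{-}\mathsf{Det}}
\newcommand{\Cl}{(\mathsf{Cl})}
\newcommand{\TI}{\mathit{TI}}
\newcommand{\WO}{\mathit{WO}}
\newcommand{\BH}{\mathcal{BH}}
\newcommand{\KB}{\mathit{KB}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Th}{\mathsf{D}}
\newcommand{\ltwo}{\mathrm{L}_2}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\mn}{\mathrm{min}}

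\title{An ordinal analysis of $\Sigma^0_2$ determinacy\\ and of its admissible extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We determine the proof-theoretic ordinal of $\Sigma^0_2$ determinacy, or equivalently of $\Sigma^1_1$ inductive definitions. This is done over $\aca$, with full induction, and for the admissible extension in the sense of J\"ager and Rathjen.

The notations arise from Buchholz's collapsing function $\psi$ by one change: the symbol $\psi$ binds a variable. This turns every dilator $S$ into a lexicographically ordered term system $\Psi_S$. We prove in $\aca$ that $\Sigma^0_2$ determinacy holds if and only if $\Psi_S$ is a dilator whenever $S$ is. The ordinals are obtained by iterating this construction. In place of cut elimination we use a short recursive procedure on trees.
\end{abstract}

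\section{Introduction}

This paper gives an ordinal analysis of $\Sigma^0_2$ determinacy, $\Det$. Its starting point is the work of J\"ager and Rathjen \cite{jr} on admissible extensions. They show, for several theories $T$ of second order arithmetic, that erecting Kripke-Platek set theory $\kp$ on top of $T$ amounts to adding transfinite induction below the Bachmann-Howard ordinal $\BH$. Their method leaves $T$ itself unanalyzed, so it leads to an ordinal only when an analysis of $T$ is available.

In the determinacy hierarchy this is the case up to $\Delta^0_2$ games, which correspond to $\Pi^1_1$ transfinite recursion \cite{tanaka90}. The next level is much stronger. By Tanaka \cite{tanaka91}, $\Det$ corresponds to $\Sigma^1_1$ inductive definitions. Their closure ordinal is the least $\Sigma^1_1$-reflecting ordinal, which lies above the least ordinals that are recursively Mahlo, $\Pi_n$-reflecting or $\Pi^1_1$-reflecting \cite{ra,aanderaa}. The analyses of stronger systems by Rathjen \cite{rathjen05} and Arai \cite{arai} provide upper bounds. To our knowledge, neither the exact ordinal of $\Det$ nor an equivalent well-ordering principle was known.

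We supply both. For a dilator $S$ and a linear order $X$, the order $\Psi_S(X)$ consists of the elements of $X$, regarded as variables, and of terms $\psi x.\sigma$. Here $x$ is a new variable above $X$, and $\sigma\in S(\Psi_S(X+x))$ satisfies the usual normal form condition. Theorem~\ref{t:equiv} states that, over $\aca$,
\[ \Det \quad\Longleftrightarrow\quad \mbox{$\Psi_S$ is a dilator for every dilator $S$.} \]
Iterating the construction $\lambda$ times gives a primitive recursive well-ordering of type $\theta_\lambda$. By Theorems~\ref{t:ordinal} and~\ref{t:kp},
\begin{gather*}
|\aca+\Det|=\theta_\omega,\qquad |\mathsf{ACA}+\Det|=\theta_{\varepsilon_0},\\
|\kp+(\Det^*)|=\theta_{\BH}.
\end{gather*}

The closest earlier results are due to Freund \cite{freund19}, who characterized $\Pi^1_1$ comprehension by a collapsing principle for dilators, and to Freund and Rathjen \cite{fr}, who reached $\Pi^1_1$ transfinite recursion. If the bound variables are never used, $\Psi_S(\varnothing)$ becomes the $1$-fixed point of $S$ from \cite{fr}, and the principle is then equivalent to $\Pi^1_1$ comprehension. Collapsing functions are viewed as binders in Towsner's polymorphic notations \cite{towsner25}, which aim at fragments of $\Pi^1_2$ comprehension; see also \cite{towsner24}. His notation systems differ from ours.

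The next two sections present the theories and the notations, and Section~\ref{s:wo} contains the well-ordering proof. In Section~\ref{s:trees} we derive determinacy from a closure principle for trees and prove the collapsing theorem, which is the central step. Section~\ref{s:bounds} extracts the ordinal bounds. The final section treats the admissible extension.

\section{The theories}

We follow Simpson \cite{simpson} for the language $\ltwo$ of second order arithmetic and its subsystems. Games are played on $\Nbb$. The principle $\Det$ says that a game is determined if the winning condition of player I is $\Sigma^0_2$, with set parameters.

Such a condition on a play $g$ can be written as $\exists i\forall j\,(i,g\res j)\in R$. For a finite sequence $s$, let $i(s)$ be the least $i$ such that $i=|s|$ or $(i,s\res j)\in R$ for all $j\leq|s|$. This number does not decrease when $s$ is extended. Call $s$ \emph{marked} if it increased at the last step. Then I wins $g$ iff only finitely many initial segments of $g$ are marked. In particular, $\Det$ can be taken to be a single sentence.

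We fix a standard primitive recursive system of ordinal notations that extends past the ordinals $\lambda$ under consideration. Up to $\BH$ we use the one in \cite{jr}. The scheme $\TI({<}\lambda)$ consists of transfinite induction for all $\ltwo$ formulas up to each fixed $\beta<\lambda$. We set
\[ \Th_\omega:=\aca+\Det,\qquad \Th_\lambda:=\Th_\omega+\TI({<}\lambda)\quad\mbox{for $\varepsilon$-numbers $\lambda$}. \]
Thus $\Th_{\varepsilon_0}$ is equivalent to $\mathsf{ACA}+\Det$, the theory with full induction. The ordinal $|T|$ of a theory $T$ is the supremum of the order types of the primitive recursive orderings that $T$ proves to be well-orderings.

Besides textbook facts, we use the following two results and the theorem of J\"ager and Rathjen quoted in Section~\ref{s:kp}.

\begin{theorem}[Tanaka \cite{tanaka90,tanaka91}, MedSalem and Tanaka \cite{mt}]\label{t:id}
$\Th_\omega$ proves $\Pi^1_1$ comprehension and the following scheme. Let $\Gamma$ be an operator on sets of numbers, not necessarily monotone, such that $p\in\Gamma(R)$ is a $\Sigma^1_1$ formula with parameters. Then there is a prewellordering $\preceq$ of a set $F$ such that $\Gamma(F)\subseteq F$ and
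\[ F_{\preceq p}=F_{\prec p}\cup\Gamma(F_{\prec p})\quad\mbox{for all $p\in F$}. \]
\end{theorem}

\begin{theorem}[Gentzen's bound; see \cite{schuette}]\label{t:gentzen}
A primitive recursive tree that is provably well-founded in $\aca$ has rank less than $\varepsilon_0$. If it is provably well-founded in $\aca+\WO(\beta)$, its rank is less than the first $\varepsilon$-number above $\beta$.
\end{theorem}

\section{Ordinal notations}

\subsection{Dilators}

Following Girard \cite{girard}, a \emph{predilator} is a functor $S$ on the category of linear orders and order embeddings, together with a natural assignment of finite \emph{supports} $\supp(\sigma)\subseteq X$ to the elements $\sigma\in S(X)$, such that for all embeddings $e,e':X\to Y$:
\begin{enumerate}[(i)]
\item The range of $S(e)$ consists of those elements whose support is contained in the range of $e$.
\item If $e\leq e'$ pointwise, then $S(e)\leq S(e')$ pointwise.
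\end{enumerate}
We call (ii) \emph{monotonicity}. A \emph{dilator} is a predilator that maps well-orders to well-orders. In $\ltwo$, predilators are coded by their restrictions to finite orders; see \cite[Section~2]{freund20}.

If $X\subseteq Y$, we identify $S(X)$ with a suborder of $S(Y)$. We write $S\hookrightarrow S'$ if there is a natural family of embeddings $S(X)\to S'(X)$. By (i), such embeddings do not enlarge supports. Predilators are closed under composition, ordered sums and lexicographic products. They are also closed under $S\mapsto\omega^S$, where $\omega^S(X)$ consists of the formal sums $\omega^{a_1}+\dots+\omega^{a_n}$ with $a_1\geq\dots\geq a_n$ in $S(X)$, ordered lexicographically. In $\aca$, all these operations preserve dilators, provided that sums are taken along well-orders.

\subsection{Collapsing with a bound variable}

We write $X+x$ for $X$ with a new largest element $x$, whose name is immaterial.

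\begin{definition}
Let $S$ be a predilator. Define predilators $T_d$ by
\[ T_0(X):=X,\qquad T_{d+1}(X):=X+S(T_d(X+x)). \]
An element $\sigma$ of the second summand is written $\psi x.\sigma$. The inclusion $T_0\subseteq T_1$ induces natural inclusions $T_d\subseteq T_{d+1}$, and $T=T_S$ is the union of these predilators. The elements of $T(X)$ are called \emph{terms} and those of $X$ \emph{variables}. The \emph{depth} of a term is the least $d$ for which it lies in $T_d(X)$.
\end{definition}

So variables precede all other terms, and $\psi x.\sigma<\psi x.\tau$ iff $\sigma<\tau$. Embeddings act by renaming the free variables. We write $[\eta/x]$ for the action of an embedding that sends $x$ to $\eta$ and fixes the other free variables. Any $\sigma\in S(T(X))$ also belongs to $S(T(X+y))$, so we may form the term $\psi y.\sigma\in T(X)$, in which $y$ does not occur.

\begin{definition}
Normal terms are defined by recursion on the depth.
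\begin{enumerate}
\item Variables are \emph{normal}.
\item An element $\sigma\in S(T(X))$ is \emph{proper} if every $u\in\supp(\sigma)\subseteq T(X)$ is normal and satisfies $u<\psi y.\sigma$, where $y$ is new.
\item A term $\psi x.\sigma\in T(X)$ is \emph{normal} if $\sigma\in S(T(X+x))$ is proper.
\end{enumerate}
$\Psi_S(X)$ is the set of normal terms in $T_S(X)$.
\end{definition}

In other words, every immediate subterm $\psi y.\tau$ of a normal term $\psi x.\sigma$ satisfies $\tau<\sigma$, the comparison being made over $X+x+y$. Embeddings preserve and reflect normality and properness. Hence $\Psi_S$ is a predilator, and it is primitive recursive in $S$. Note that a bound variable counts as larger than every free variable of its term, also after renaming.

\subsection{The ordinals $\theta_\lambda$}

\begin{definition}
Let $S_0$ be the identity functor, and put
\[ S_{\beta+1}:=\Psi_{\omega^{S_\beta+1}},\qquad S_\lambda:=\sum_{\beta<\lambda}S_\beta\quad\mbox{for limits $\lambda$}. \]
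For a limit $\lambda$, let $\theta_\lambda$ be the order type of $S_\lambda(\varnothing)$. Let $\Jcal_\lambda$ be the class of predilators $S$ with $S\hookrightarrow S_\beta$ for some $\beta<\lambda$.
\end{definition}

The elements of these orders are finite expressions, compared by recursion on their size. So the $S_\beta$ are uniformly primitive recursive. For finite $k$, the system $S_k$ is built from sums of $\omega$-powers, $k$ constants and $k$ collapsing symbols, much like the finite stages of Buchholz's system \cite{buchholz}. By Theorem~\ref{t:wo} below, all $S_\beta$ are dilators, and hence so are all members of $\Jcal_\lambda$.

\begin{lemma}\label{l:J}
If $\beta\leq\gamma$, then $S_\beta\hookrightarrow S_\gamma$. The class $\Jcal_\lambda$ contains the identity and the constant ordinals below $\varepsilon_0$. It is closed under finite sums and products and under the operations $S\mapsto\omega^S$ and $S\mapsto\Psi_S$.
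\end{lemma}

\begin{proof}
Every $\sigma\in S(X)$ is proper, as its support consists of variables. So $\sigma\mapsto\psi y.\sigma$ shows that $S\hookrightarrow\Psi_S$, and we obtain
\[ S_\beta\hookrightarrow S_\beta+1\hookrightarrow\omega^{S_\beta+1}\hookrightarrow S_{\beta+1}. \]
This gives the first assertion and closure under $S+1$ and $\omega^S$. Starting from the empty order we get the constants. Next, $S+S\hookrightarrow\omega^{S+1}$ by $a\mapsto\omega^a$ on the first copy and $a\mapsto\omega^{\top}+\omega^a$ on the second, where $\top$ is the added element. Similarly, $S\times S\hookrightarrow\omega^{S+S}$.

Finally, an embedding $S\hookrightarrow S'$ induces $T_S\hookrightarrow T_{S'}$ by recursion on the depth. Normality is preserved since supports are not enlarged. Thus $S\hookrightarrow S_\beta$ implies $\Psi_S\hookrightarrow S_{\beta+1}$.
\end{proof}

\section{The well-ordering proof}\label{s:wo}

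In this section we work in $\Th_\omega$. We fix a dilator $S$ and write $\Psi$ for $\Psi_S$. An element of a linear order is \emph{ill-founded} if an infinite descending sequence starts from it, and \emph{well-founded} otherwise.

\begin{lemma}[Reflection]\label{l:refl}
Every well-order $X$ is contained in a well-order $\Lambda$ of limit type with the following property. If $u$ is ill-founded in $\Psi(\Lambda+x)$, then there is an $\eta\in\Lambda$, above all free variables of $u$ other than $x$, such that $u[\eta/x]$ is ill-founded in $\Psi(\Lambda)$.
\end{lemma}

\begin{proof}
We may assume that $X$ has limit type. Code a term by its shape over a finite order together with the list of its free variables. Then its code does not change when the order of variables is enlarged.

Let $R$ be a reflexive linear order on a set of numbers. Let $N(R)$ consist of the pairs $\langle u,i\rangle$ outside the field of $R$ such that $i\in\Nbb$ and $u$ is ill-founded in $\Psi(X+R+x)$. Put
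\[ \Gamma(R):=\{(m,n): n\in N(R),\mbox{ and $m$ is in the field of $R$ or $n\geq m\in N(R)$}\}. \]
For all other sets $R$ put $\Gamma(R):=\varnothing$. This operator is $\Sigma^1_1$. Let $F$ and $\preceq$ be given by Theorem~\ref{t:id}.

Arithmetical induction along $\preceq$ shows that the stages form a chain of linear orders under end extension, and that for each $u$ all pairs $\langle u,i\rangle$ enter the field simultaneously. The stage $F_{\preceq p}$ results from $F_{\prec p}$ by appending the block $N(F_{\prec p})$ in type $\omega$. Hence $\Lambda:=X+F$ is a well-order of limit type.

Let $u$ be ill-founded in $\Psi(\Lambda+x)$. Since $\Gamma(F)\subseteq F$, the number $\eta:=\langle u,0\rangle$ is in the field of $F$. So $\eta\in N(F_{\prec p})$ for some $p$, and $u$ is already an ill-founded element of $\Psi(X+F_{\prec p}+x)$. As $\eta$ lies above $X+F_{\prec p}$, we can apply the embedding into $\Lambda$ that sends $x$ to $\eta$.
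\end{proof}

\begin{theorem}\label{t:wo}
$\Th_\omega$ proves that $\Psi_S$ is a dilator for every dilator $S$.
\end{theorem}

\begin{proof}
It suffices to show that $\Psi(\Lambda)$ is well-ordered for $\Lambda$ as in Lemma~\ref{l:refl}. By $\Pi^1_1$ comprehension, the well-founded parts of $\Psi(\Lambda)$ and $\Psi(\Lambda+x)$ are sets. They contain all variables. Let $W$ be the well-founded part of $\Psi(\Lambda+x)$. Then $S(W)$ is a well-order.

\smallskip\noindent
\emph{Claim.} Let $\psi x.\sigma\in\Psi(\Lambda)$, and suppose that all its predecessors in $\Psi(\Lambda)$ of smaller depth are well-founded. Then $\sigma\in S(W)$.

\smallskip
Otherwise some $u\in\supp(\sigma)$ is ill-founded in $\Psi(\Lambda+x)$. Take $\eta$ as in Lemma~\ref{l:refl}, and choose $\eta'\geq\eta$ in $\Lambda$ above all free variables of $\psi x.\sigma$. Since $\sigma$ is proper, we have $u<\psi y.\sigma$ over $\Lambda+x$. We substitute $\eta'$ for $x$ and use monotonicity twice:
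\[ u[\eta/x]\;\leq\;u[\eta'/x]\;<\;\psi y.(\sigma[\eta'/x])\;\leq\;\psi y.(\sigma[y/x])\;=\;\psi x.\sigma. \]
So $u[\eta/x]$ is an ill-founded predecessor of smaller depth. This contradiction proves the claim.

\smallskip
Now assume that $\Psi(\Lambda)$ has ill-founded elements. The claim applies to one of least depth. Hence there is a least $\sigma\in S(W)$ such that $\psi x.\sigma$ is normal and ill-founded. Among the ill-founded predecessors of $\psi x.\sigma$, choose a term $\psi x.\tau$ of least depth. The claim yields $\tau\in S(W)$. But $\tau<\sigma$, contrary to the choice of $\sigma$.
\end{proof}

\section{Trees and collapsing}\label{s:trees}

Throughout this section we work in $\aca$.

\subsection{Trees and rankings}

Our trees depend functorially on a linear order, as in Girard's $\beta$-logic. A \emph{position} over a linear order $Y$ is a finite sequence of elements of the ordered sum $\Nbb+Y$. Its \emph{pattern} records which entries are numbers, which numbers they are, and how the remaining entries compare. Patterns are coded by numbers.

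\begin{definition}
A \emph{tree} is a nonempty set $A$ of patterns that is closed under initial segments.
\begin{enumerate}
\item $A(Y)$ is the set of positions over $Y$ whose pattern is in $A$. A \emph{path} through $A(Y)$ is an infinite sequence all of whose finite initial segments lie in $A(Y)$.
\item A \emph{branch} of $A$ is an infinite sequence of patterns in $A$, starting with the empty one, each of which extends its predecessor by one entry.
\item $\KB(A)(Y)$ is the set of positions over $Y$ all of whose proper initial segments lie in $A(Y)$. It carries the Kleene-Brouwer order: $\tau<\sigma$ iff $\tau$ properly extends $\sigma$ or is smaller at the first place where they differ.
\item A \emph{ranking} of $A$ in a predilator $S$ is a natural family of maps $r:A(Y)\to S(Y)$ such that $r(\tau)<r(\sigma)$ whenever $\tau$ properly extends $\sigma$.
\end{enumerate}
\end{definition}

A branch $f$ describes a path over a linear order $Y_f$, consisting of its non-numerical entries. This order is recursive in $f$ and need not be well-founded. Clearly $\KB(A)$ is a predilator. By the usual Kleene-Brouwer argument, it is a dilator iff $A(Y)$ has no path for any well-order $Y$.

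\subsection{A closure principle}

Let $\Cl$ be the following statement.
\begin{quote}
For every sequence $(D_n)$ of trees there are a well-order $\alpha$, a set $N$ and a sequence $(p_n)_{n\in N}$ such that $p_n$ is a path through $D_n(\alpha)$ for $n\in N$, while $D_n(\alpha+1)$ has no path for $n\notin N$.
\end{quote}
The ordinals at which functors become ill-founded were related to $\Sigma^1_1$ reflection by Aguilera and Pakhomov \cite{ap}. The next proof is a version of Wolfe's argument \cite{wolfe}.

\begin{lemma}\label{l:det}
$\Cl$ implies $\Det$.
\end{lemma}

\begin{proof}
Applied to trees with numerical entries only, $\Cl$ yields $\Pi^1_1$ comprehension. So open games are determined \cite[V.8]{simpson}.

Consider a game in which I wins iff finitely many marked sequences occur. A \emph{$Y$-certificate} at a finite sequence $s$ is a strategy for I from $s$ onward, together with a labeling by elements of $Y$ of the marked proper extensions of $s$ that follow the strategy. The labels must decrease strictly along extensions. If $Y$ is a well-order, the strategy is winning. We can list a certificate by giving a move and a label (or $0$) for each finite sequence in turn. Each requirement concerns the pattern of finitely many entries of this list. So there are trees $D_s$, uniformly in $s$, such that the paths through $D_s(Y)$ are the lists of $Y$-certificates at $s$.

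Let $\alpha$, $N$ and $(p_s)$ be given by $\Cl$. If the empty sequence is in $N$, then I has a winning strategy. Assume that it is not. For $s\notin N$, let $G_s$ be the open game that starts at $s$ and is won by II iff a marked proper extension of $s$ is reached and the first such extension is outside $N$.

Suppose that I has a winning strategy in $G_s$. Follow it until a marked $t$ appears, so that $t\in N$. Label $t$ by the top element of $\alpha+1$ and continue according to $p_t$. This defines an $(\alpha+1)$-certificate at $s$, which is impossible.

Hence I has no winning strategy in the open game in which he first selects some $s\notin N$ and $G_s$ is then played. A winning strategy for II in this game provides winning strategies in all the $G_s$. Using them one after another, II produces infinitely many marked sequences in the original game.
\end{proof}

\subsection{The search tree}

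For a branch $f$, let $W^f_n$ be the $n$-th set recursively enumerable in $f$, and let $W^f_{n,\ell}$ be the part enumerated by stage $\ell$. We arrange that $W^f_{n,\ell}$ contains only numbers below $\ell$ and depends only on the pattern of the first $\ell$ entries.

Let $D^f_n$ consist of the patterns $a$ none of whose nonempty initial segments is in $W^f_{n,|a|}$. This is a tree, and whether $a\in D^f_n$ is decided by the first $|a|$ entries of $f$. The family is universal: for any sequence $(E_i)$ of trees recursive in $f$, there is a recursive map $i\mapsto n(i)$ such that $E_i(Y)$ and $D^f_{n(i)}(Y)$ have the same paths for all $Y$.

Given a tree $A$, we now define a tree $A^\cl$. It searches for a path through $A$, with branch $f$, together with witnesses to $\Cl$ for $(D^f_n)$. We use an extra index $\ast$, regarded as smaller than all numbers. A \emph{name} is a finite sequence whose members are numbers, pairs $(m,i)$ of numbers, or the symbol $\top$.

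\begin{definition}\label{d:cl}
A position in $A^\cl(Y)$ is a list of answers to finitely many of the following questions, subject to the stated rules.
\begin{enumerate}[(a)]
\item Question $(\ast,i)$ asks for the $i$-th entry of a sequence $p_\ast$. The initial segments of $p_\ast$ must lie in $A(Y)$. We write $f$ for their patterns.
\item Question $[n]$ is answered by $0$, read as $n\in N$, or by $1$, read as $n\notin N$.
\item If $n\in N$, question $(n,i)$ asks for the $i$-th entry of a sequence $p_n$ whose initial segments must lie in $D^f_n(Y)$. If $n\notin N$, the answer is $0$.
\item There is a question $[n,c]$ for every name $c$. The name \emph{denotes} the position over $Y+\top$ obtained by replacing each pair $(m,i)$ by its answer. The question is \emph{active} if $n\notin N$ and $c$ denotes an element of $D^f_n(Y+\top)$. Active questions are answered by elements of $Y$ and the others by $0$. The \emph{descent rule} demands: if $[n,c]$ and $[n,c']$ are active and $c'$ properly extends $c$, then $[n,c']$ has the smaller answer.
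\end{enumerate}
The questions are answered in a fixed primitive recursive order of type $\omega$. In it, the questions $[n]$ occur in increasing order of $n$, and for each index $m$ the questions $(m,i)$ occur in increasing order of $i$. Further, $(n,i)$ comes after $[n]$ and $(\ast,i)$, and $[n,c]$ comes after $[n]$, $(\ast,|c|)$ and all pairs in $c$.
\end{definition}

With this order, the pattern of a list determines whether it obeys the rules. So $A^\cl$ is a tree, primitive recursive in $A$.

\begin{lemma}\label{l:path}
If $Y$ is a well-order and $A^\cl(Y)$ has a path, then $\Cl$ holds for every sequence of trees that is recursive in the associated branch $f$ of $A$.
\end{lemma}

\begin{proof}
The path provides $N$ and $(p_n)_{n\in N}$. Let $\alpha\subseteq Y$ consist of the non-numerical entries of these $p_n$. Suppose that $n\notin N$ and that $D^f_n(\alpha+\top)$ has a path. Naming its entries, we get an increasing sequence of names $c$ for which $[n,c]$ is active. The answers descend in $Y$, which is impossible. So $\Cl$ holds for the universal family $(D^f_n)$.
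\end{proof}

\subsection{Collapsing}

The idea of the next proof is to answer ``$n\notin N$'' by default. When asked for the value of a position $s$ of $D^f_n$, we start afresh with the answer ``$n\in N$'' and present $s$ as the beginning of the path $p_n$. The point at which this second attempt runs out of information serves as the value of $s$. This use of one side of a case distinction to answer the other is modeled on Buchholz's $\Omega$-rule \cite{bfps}. Since $s$ may contain $\top$, the second attempt needs a new variable, and $\psi$ binds it.

\begin{theorem}[Collapsing]\label{t:collapse}
Let $A$ be a tree and $S:=\KB(A^\cl)$. If $S(\Psi_S(\omega))$ is a well-order, then $A$ has a ranking in $\Psi_S$.
\end{theorem}

\begin{proof}
Write $\Psi$ for $\Psi_S$. Let $K(Y)$ be the Kleene-Brouwer order on all positions over $Y$. Then $S\subseteq K$ and $T_S\subseteq T_K$. We first compute in $T_K$ and show afterwards that only terms of $\Psi$ arise.

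Let $Z$ be a finite linear order. A \emph{supply} over $Z$ is a finite family $P=(P_m)_{m\in I}$, where $\ast\in I\subseteq\{\ast\}\cup\Nbb$, such that $P_\ast\in A(Z)$ and
\[ |P_n|\leq|P_\ast|\quad\mbox{and}\quad P_n\in D^f_n(Z)\qquad\mbox{for all numbers $n\in I$}. \]
Here $f$ is the pattern of $P_\ast$.

The \emph{run} of $P$ goes through the questions in order and builds a position over $T_K(Z)$, starting from the empty one. If it halts, its \emph{output} is the position built so far, and it is said to \emph{wait} for some index in $I$. The instructions are as follows.
\begin{enumerate}[(R1)]
\item At $[n]$, append $0$ if $n\in I$ and $1$ otherwise.
\item At $(m,i)$ with $m\in I$, append the $i$-th entry of $P_m$. If there is no such entry, halt and wait for $m$.
\item At an active question $[n,c]$, the name $c$ denotes a position $s$ over $Z+x$, where $x$ stands for $\top$. Let $P'$ be the supply over $Z+x$ that consists of the $P_m$ with $m<n$ and of $P'_n:=s$. Call the run of $P'$. If it halts with output $\tau$, append $\psi x.\tau$. If it waits for $n$, continue. If it waits for some $m<n$, halt and wait for $m$.
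\item At any other question, append $0$.
\end{enumerate}
In (R3), $P'$ is a supply because $(\ast,|c|)$ has already been answered. We establish five facts about this recursive procedure.

\medskip\noindent
(1) \emph{Runs commute with embeddings of $Z$.} Indeed, all decisions depend only on patterns.

\medskip\noindent
(2) \emph{Let $P$ and $Q$ be supplies over $Z$ with the same index set, each $P_m$ being an initial segment of $Q_m$. Assume that both runs halt, and that the run of $P$ has output $\sigma$ and waits for $m$. If $Q_m=P_m$, then the run of $Q$ also has output $\sigma$ and waits for $m$. Otherwise its output is smaller than $\sigma$.}

We use induction on the number of steps in the run of $P$, calls included. Consider a call at $[n,c]$ after which this run continues. The called run waits for $n$, and the corresponding supplies satisfy $P'_n=Q'_n$. By the induction hypothesis, the run of $Q$ appends the same term and continues as well. So the two runs agree up to the question at which the run of $P$ halts.

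If it halts by (R2), then the run of $Q$ halts in the same way when $Q_m=P_m$, and goes on to a proper extension of $\sigma$ otherwise. If it halts by (R3), then $\sigma=\pi^\frown\langle\psi x.\tau\rangle$, where the called run waits for $m$. When $Q_m=P_m$, the induction hypothesis shows that the run of $Q$ halts in the same way. Otherwise its call returns some $\tau'<\tau$. Its output then begins with $\pi^\frown\langle\psi x.\tau'\rangle$ and so is smaller than $\sigma$.

\medskip\noindent
(3) \emph{Suppose that the run of $P$ calls the run of $P'$ at $[n,c]$. Let $\pi$ be the position that the former had built on arriving at $[n]$. Then the calling position begins with $\pi^\frown\langle1\rangle$, and the run of $P'$ reaches $\pi^\frown\langle0\rangle$.}

The first assertion holds because $[n,c]$ is active. Before $[n]$, a run consults and passes on only those parts of its supply that have index below $n$. So up to that point the run of $P'$ coincides with the run of $P$, regarded as a supply over $Z+x$. By (1) it builds $\pi$. It then appends $0$.

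\medskip\noindent
(4) \emph{Whenever a run over $Z$ arrives at a question, its current position lies in $A^\cl(\Psi(Z))$. Every output is a proper element of $S(\Psi(Z))$.}

We use induction on the number of steps performed. The outputs of completed calls are proper, so the terms appended in (R3) lie in $\Psi(Z)$. All rules of Definition~\ref{d:cl} other than the descent rule hold by the instructions and the definition of a supply. Suppose that the run has continued past active questions $[n,c]$ and $[n,c']$, where $c'$ properly extends $c$. The two called supplies differ only at the index $n$, where the one for $c'$ is longer. The run called for $c$ waits for $n$. So (2) yields the descent rule.

An output is therefore a position in $A^\cl(\Psi(Z))$, possibly extended by one normal term. Thus it lies in $S(\Psi(Z))$. If $\psi x.\tau$ is an entry of the output $\sigma$, then by (3) there is a $\pi$ such that $\tau$ begins with $\pi^\frown\langle0\rangle$ and $\sigma$ begins with $\pi^\frown\langle1\rangle$. Hence $\tau<\sigma$ over $Z+x$, and $\sigma$ is proper.

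\medskip\noindent
(5) \emph{Every run halts.}

The run of $P$ cannot pass the question $(\ast,|P_\ast|)$. If it does not halt, it therefore makes a call that never returns. The same then holds for the called run, and so on. Let $\sigma_0,\sigma_1,\dots$ be the positions at which these calls are made. This sequence exists by arithmetical comprehension, and by (4),
\[ \sigma_k\in S(\Psi(Z+x_1+\dots+x_k))\subseteq S(\Psi(Z+\omega)). \]
By (3), $\sigma_k$ begins with some $\pi^\frown\langle1\rangle$ such that the next run reaches $\pi^\frown\langle0\rangle$. That run makes its non-returning call only afterwards, so $\sigma_{k+1}<\sigma_k$. Since $Z+\omega\cong\omega$, this contradicts the hypothesis of the theorem.

\medskip
For $p\in A(Z)$, let $\sigma_p$ be the output for the supply that consists of $P_\ast:=p$ alone. This run can only wait for $\ast$. Put $r(p):=\psi y.\sigma_p$ with a new variable $y$. By (4) we have $r(p)\in\Psi(Z)$, and by (2) the map $r$ decreases along proper extensions. By (1) it is natural, so it extends from finite orders to all linear orders.
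\end{proof}

\begin{theorem}\label{t:equiv}
The following are equivalent over $\aca$:
\begin{enumerate}[(i)]
\item $\Det$.
\item For every dilator $S$, the predilator $\Psi_S$ is a dilator.
\item For every dilator $S$, the order $\Psi_S(\omega)$ is a well-order.
\item $\Cl$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{t:wo} shows that (i) implies (ii), and (iii) is a special case of (ii). Lemma~\ref{l:det} shows that (iv) implies (i).

Assume (iii), and suppose that $\Cl$ fails for some sequence of trees. Let $A$ consist of the initial segments of a function $p:\Nbb\to\Nbb$ that codes this sequence. By Lemma~\ref{l:path}, $S:=\KB(A^\cl)$ is a dilator. Hence $\Psi_S(\omega)$ and $S(\Psi_S(\omega))$ are well-orders. The ranking from Theorem~\ref{t:collapse} turns $p$ into an infinite descending sequence in $\Psi_S(\varnothing)\subseteq\Psi_S(\omega)$, a contradiction.
\end{proof}

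\section{The ordinal bounds}\label{s:bounds}

From now on we argue in ordinary mathematics. For a limit $\lambda$, call a tree \emph{$\lambda$-bounded} if it has a ranking in some member of $\Jcal_\lambda$.

\begin{lemma}\label{l:kb}
A tree $A$ is $\lambda$-bounded iff $\KB(A)\in\Jcal_\lambda$.
\end{lemma}

\begin{proof}
The inclusion of $A$ in $\KB(A)$ is a ranking. Conversely, let $r$ be a ranking in $S\in\Jcal_\lambda$. Send $\sigma=\langle m_0,\dots,m_{\ell-1}\rangle\in\KB(A)(Y)$ to
\[ \omega^{(r(\sigma\res0),\,m_0)}+\dots+\omega^{(r(\sigma\res(\ell-1)),\,m_{\ell-1})}+\omega^{(r(\sigma),\,\top)}, \]
omitting the last summand if $\sigma\notin A(Y)$. The exponents decrease in the lexicographic product $S(Y)\times(\Nbb+Y+\top)$. The map is a natural order embedding, so Lemma~\ref{l:J} applies.
\end{proof}

\subsection{Least elements}

A second operation on trees takes care of $\aca$. It supplies Turing jumps and least elements by finite approximation, as in the $\varepsilon$-substitution method and in Marcone and Montalb\'an \cite{mm}.

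\begin{definition}
A path through $A^\mn(Y)$ is a concatenation of blocks $\langle p(e),i_e,v_e,t_e\rangle$ for $e\in\Nbb$. Here $p$ is a path through $A(Y)$, with branch $f$, and for each $e$ one of the following holds:
\begin{enumerate}[(a)]
\item $(i_e,v_e,t_e)=(1,0,0)$ and $W^f_e$ is empty.
\item $i_e=0$, $t_e\in\Nbb$, $v_e\leq p(j)$ for all $j\in W^f_e$, and $v_e=p(j)$ for some $j\in W^f_{e,t_e}$.
\end{enumerate}
Precisely, a position with exactly $\ell$ complete blocks belongs to $A^\mn(Y)$ iff $p\res\ell\in A(Y)$ and each of these blocks satisfies (a) or (b) with $W^f_{e,\ell}$ in place of $W^f_e$. The last clause of (b) is required only if $t_e\leq\ell$. We put
\[ A^+:=(A^\cl)^\mn. \]
\end{definition}

\begin{lemma}[Reduction]\label{l:red}
If $A^+$ is $\lambda$-bounded, then so is $A$.
\end{lemma}

\begin{proof}
We first show that every tree $B$ has a ranking in $\KB(B^\mn)$. Send $p\in B(Y)$, of length $\ell$ and pattern $f$, to the following position with $\ell$ blocks. Block $e$ is $\langle p(e),1,0,0\rangle$ if $W^f_{e,\ell}$ is empty. Otherwise it is $\langle p(e),0,v,t\rangle$, where $v$ is the least $p(j)$ with $j\in W^f_{e,\ell}$, and $t$ is the first stage at which some $j$ with $p(j)=v$ is enumerated. When $p$ is extended, new blocks are added. An old block either stays the same or becomes lexicographically smaller. So this map is a ranking.

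Now let $A^+$ be $\lambda$-bounded. By Lemma~\ref{l:kb} and the case $B=A^\cl$, the tree $A^\cl$ is $\lambda$-bounded. Hence $S:=\KB(A^\cl)$ lies in $\Jcal_\lambda$, and so does $\Psi_S$ by Lemma~\ref{l:J}. Both are therefore dilators, and Theorem~\ref{t:collapse} gives a ranking of $A$ in $\Psi_S$.
\end{proof}

\subsection{Models from branches}

Let $A_0$ be a primitive recursive tree and put $A_{k+1}:=A_k^+$. These trees are uniformly primitive recursive. A branch of $A_{k+1}$ contains a branch of $A_k^\cl$, which contains a branch of $A_k$, in each case at fixed primitive recursive places. We call the branch of $A_k$ its \emph{projection}. Finite patterns are projected in the same way, using complete blocks only. A sequence of branches $f_k$ of $A_k$ is \emph{coherent} if $f_k$ is always the projection of $f_{k+1}$.

\begin{lemma}\label{l:model}
Let $\Mcal$ be a model of $\aca$ and $(f_k)$ a coherent sequence of branches in $\Mcal$. Here either $k$ ranges over the standard numbers, or $k$ ranges over all numbers of $\Mcal$ and the sequence belongs to $\Mcal$. Let $\Ncal$ have the numbers of $\Mcal$ and those sets that are, in $\Mcal$, recursive in some $f_k$. Then $\Ncal$ is a model of $\Th_\omega$ in which $A_0(Y)$ has a path for some well-order $Y$.
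\end{lemma}

\begin{proof}
Let $g_k$ be the branch of $A_k^\cl$ contained in $f_{k+1}$. It computes $f_k$, and the entries $i_e$ of $f_{k+1}$ compute its jump. Hence $\Ncal$ satisfies $\aca$.

We claim that each $Y_{g_k}$ is a well-order in $\Ncal$. A nonempty subset $U$ in $\Ncal$ is recursive in $g_j$ for some $j\geq k$. The entries of $g_k$ occur in $g_j$ at recursively determined places and compare there in the same way. The places of those that lie in $U$ form a set $W^{g_j}_e$. Block $e$ of $f_{j+1}$ then provides a least element of $U$.

By Lemma~\ref{l:path}, applied in $\Ncal$, the principle $\Cl$ holds there. So does $\Det$, by Lemma~\ref{l:det}. Finally, $f_0$ gives a path through $A_0(Y_{g_0})$.
\end{proof}

\subsection{The main bound}

\begin{theorem}\label{t:bound}
Let $\lambda$ be $\omega$ or an $\varepsilon$-number, and let $A_0$ be a primitive recursive tree. If $\Th_\lambda$ proves that $\KB(A_0)$ is a dilator, then $\KB(A_0)\hookrightarrow S_\beta$ for some $\beta<\lambda$.
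\end{theorem}

\begin{proof}
By Lemma~\ref{l:kb} we have to show that $A_0$ is $\lambda$-bounded.

\smallskip\noindent
(i) $\lambda=\omega$. By Lemma~\ref{l:model}, no model of $\aca$ contains a coherent sequence indexed by the standard numbers. By compactness, there is a $k$ such that $\aca$ proves that $A_k$ has no branch. By Theorem~\ref{t:gentzen}, the tree of patterns $A_k$ has rank below $\varepsilon_0$. Assigning to each position the rank of its pattern gives a ranking in a constant member of $\Jcal_\omega$. Now apply Lemma~\ref{l:red} $k$ times.

\smallskip\noindent
(ii) $\lambda$ is an $\varepsilon$-number. The given proof uses transfinite induction only up to some $\gamma<\lambda$. Choose primitive recursive lengths $0=\ell_0<\ell_1<\cdots$ such that a pattern in $A_{k+1}$ of length $\ell_{k+1}$ has a projection of length at least $\ell_k$, and iterated projections to $A_k,\dots,A_0$ of length at least $k$. We define an ordinary countable tree $C$. Its nodes at level $k$ are the patterns in $A_k$ of length $\ell_k$. The parent of a node at level $k+1$ is the initial segment of length $\ell_k$ of its projection.

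Suppose that a model $\Mcal$ of $\aca+\WO(\gamma)$ contains an infinite path through $C$. For each $k$, the iterated projections of its nodes to $A_k$ extend one another and have unbounded length. They form a branch $f_k$, and $(f_k)$ is a coherent sequence in $\Mcal$. Let $\Ncal$ be as in Lemma~\ref{l:model}. The truth of any fixed formula in $\Ncal$ is arithmetical in this sequence. So $\Ncal$ satisfies transfinite induction up to $\gamma$ for all $\ltwo$ formulas, and therefore satisfies that $\KB(A_0)$ is a dilator. This contradicts Lemma~\ref{l:model}. Hence $\aca+\WO(\gamma)$ proves that $C$ is well-founded, and $C$ has rank less than $\lambda$ by Theorem~\ref{t:gentzen}.

For a node $a$ at level $k$, let $A_k[a]$ be the tree of patterns in $A_k$ that extend $a$ or are initial segments of $a$. We show by induction on the rank $\rho$ of $a$ in $C$:
\[ \mbox{$A_k[a]$ is $\omega(\rho+1)$-bounded.} \tag{$*$} \]
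The tree $A_k[a]^+$ is contained in $A_{k+1}$, and each of its patterns $b$ of length $\ell_{k+1}$ is a child of $a$ in $C$. By the induction hypothesis and Lemma~\ref{l:J}, each such $A_{k+1}[b]$ has a ranking $r_b$ in $S_{\omega\rho}$. We rank $A_k[a]^+$ in $S_{\omega\rho}+\omega$ as follows. A position of length $j<\ell_{k+1}$ receives the element $\ell_{k+1}-j$ of the second summand. Any other position receives its value under $r_b$, where $b$ is the pattern of its first $\ell_{k+1}$ entries. Since $S_{\omega\rho}+\omega\in\Jcal_{\omega(\rho+1)}$, Lemma~\ref{l:red} yields $(*)$.

At the root of $C$ we have $A_0[a]=A_0$ and $\omega(\rho+1)<\lambda$. So $A_0$ is $\lambda$-bounded.
\end{proof}

\begin{theorem}\label{t:ordinal}
If $\lambda$ is $\omega$ or an $\varepsilon$-number, then $|\Th_\lambda|=\theta_\lambda$. In particular,
\[ |\aca+\Det|=\theta_\omega\quad\mbox{and}\quad|\mathsf{ACA}+\Det|=\theta_{\varepsilon_0}. \]
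\end{theorem}

\begin{proof}
By Theorem~\ref{t:wo}, $\Th_\omega$ proves that $S_{\gamma+1}$ is a dilator if $S_\gamma$ is. It follows that, for each fixed $\beta<\lambda$, the theory $\Th_\lambda$ proves that all $S_\gamma$ with $\gamma<\beta$ are dilators. For $\lambda=\omega$ this takes finitely many steps. Otherwise we use $\TI({<}\lambda)$ and the fact that well-ordered sums of dilators are dilators. Thus $\Th_\lambda$ proves that $\sum_{\gamma<\beta}S_\gamma(\varnothing)$ is a well-order. The supremum of these order types is $\theta_\lambda$.

Conversely, suppose that $\Th_\lambda$ proves a primitive recursive ordering $\prec$ to be a well-ordering. Let $A_0$ be the tree of finite $\prec$-descending sequences of numbers. By Theorem~\ref{t:bound} it has a ranking in some $S_\beta$ with $\beta<\lambda$. The order type of $\prec$ is the rank of the root of $A_0(\varnothing)$, so it is at most that of $S_\beta(\varnothing)$.
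\end{proof}

\section{The admissible extension}\label{s:kp}

J\"ager and Rathjen formulate $\kp$, including infinity and full $\in$-induction, with an additional sort of relations on $\omega$. The set variables of $\ltwo$ are translated by this sort. They prove that $\kp$ together with the translation of $\atr$ has the same $\ltwo$ theorems as $\atr+\TI({<}\BH)$; see \cite[Section~7]{jr}. Let $\kp+(\Det^*)$ be $\kp$ together with the translation of $\aca+\Det$.

\begin{theorem}\label{t:kp}
The $\ltwo$ theorems of $\kp+(\Det^*)$ are axiomatized over $\aca$ by $\TI({<}\BH)$ and the statement that $\Psi_S$ is a dilator for every dilator $S$. Its proof-theoretic ordinal is $\theta_{\BH}$.
\end{theorem}

\begin{proof}
$\Det$ is a single $\ltwo$ sentence and implies $\atr$ over $\aca$. By the quoted result and the deduction theorem, the $\ltwo$ theorems of $\kp+(\Det^*)$ are those of $\Th_{\BH}$. Since $\BH$ is an $\varepsilon$-number, Theorems~\ref{t:equiv} and~\ref{t:ordinal} apply.
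\end{proof}

\begin{remark}
We have not located $\theta_\omega$ within the notation systems of \cite{rathjen05}, \cite{arai} or \cite{towsner25}. Nor have we treated the finite differences of $\Sigma^0_2$ sets, whose determinacy corresponds to combinations of several $\Sigma^1_1$ inductive operators \cite{mt}. It would be interesting to know whether they too can be described by collapsing functions with bound variables.
\end{remark}

\end{document}
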